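# Statistical Mechanics of Closed Non-stretching Elastica in Three Dimensional Space: Invariant Tori of the Gibbs Measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matsutani proposed to evaluate the partition function of a closed non-stretching elastica in $\mathbb R^3$ by dividing its configuration space into orbits of the nonlinear Schrödinger (NLS) and complex modified Korteweg–de Vries (CMKdV) hierarchies, each carrying a flat measure. We prove a corrected form of this formal proposal at every temperature. Almost surely, the shapes that share the spectral curve of a thermal elastica form a single torus of infinite dimension. The Gibbs measure conditioned on the spectral curve is the flat measure of that torus. The NLS and CMKdV motions exist although the curvature is a white noise, and they are linear flows on the tori.

## §1. Introduction

Since Bernoulli and Euler, a thin elastic rod has been modelled by a curve $X(s)$, parametrized by arclength, with the energy
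$$E=\int_0^L|\kappa|^2\,ds=\int_0^L|T'|^2\,ds. \tag{1-1}$$
Here $T=X'$ and $\kappa$ is the complex curvature. A closed stiff polymer that does not stretch has the formal partition function
$$\mathcal Z=\int DX\,e^{-\beta E}. \tag{1-2}$$

Matsutani [1] started from the two motions
$$\partial_tX=T\times T',\qquad \partial_tX=-T''-\tfrac32|T'|^2T, \tag{1-3}$$
which preserve the local length and the energy. Up to a phase, their curvatures obey the NLS and CMKdV equations [2,3],
$$i\kappa_t+\kappa_{ss}+\tfrac12|\kappa|^2\kappa=0,\qquad \kappa_t+\kappa_{sss}+\tfrac32|\kappa|^2\kappa_s=0 .$$
He wrote (1-2) as a sum, over the energy and the genus, of flat volumes of orbits of the two hierarchies. That expansion is formal, as is its planar counterpart [4]. In fact a thermal elastica has a Brownian tangent and infinite energy, so even the meaning of (1-3) is in question.

In this article we obtain the decomposition as a theorem. Its labels are spectral curves, encoded by a Floquet discriminant $\Delta$. The hierarchies are represented by their Darboux transformations, which need no smoothness. For all $\beta,L>0$ we prove
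$$\int DX\,e^{-\beta E}\,O(X)=\int\mathcal Z(d\Delta)\int_{\mathbb T^\infty}O\big(X(\Delta,\theta)\big)\,d\theta_1\,d\theta_2\cdots \tag{1-4}$$
for every bounded measurable function $O$ of the shape. Both motions (1-3) exist for almost every elastica and act by translating $\theta$.

The Brownian description of stiff chains is classical [5], and Fourier representations of their end-to-end distribution are known [6]. Isospectral tori of infinite dimension go back to McKean and Trubowitz [7]. Space curves lead to the focusing, non-selfadjoint spectral problem. For it, Kappeler and Topalov [8] showed that a connected component of the isospectral set is a torus when the potential is square integrable and has simple spectrum. This excludes thermal curvature. Our Theorem 1 needs no curvature and describes the whole isospectral set.

On the statistical side, McKean and Vaninsky [9] expressed the Gibbs measure of the defocusing NLS Hamiltonian in action-angle variables. The closest recent work is Deya's preprint [10], which constructs the defocusing NLS flow for white noise together with coordinates in which it is a rotation. It does not treat the focusing sign, the closure constraint or the third order flow. The invariant measures of [11] for a complex mKdV equation, and of [12] for the first motion in (1-3), live on much smoother data.

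We borrow the quaternionic Darboux transformations, their permutability and their use as a time discretization from [13,14]. Their relation to the hierarchy is explained in [15]. The comparison of commuting approximate flows in §2.6 is an idea of Killip and Vişan, used for white noise in [16]. The weak form of the first motion is that of Jerrard and Smets [17].

In §2 we construct the measure and the tori, derive (1-4), and construct the flows. In §3 we compare the result with [1] and state what remains open.

## §2. Partition Function of Closed Non-stretching Elastica in $\mathbb R^3$

### 2.1. The measure

A *closed elastica* is a Lipschitz map $X:\mathbb R/L\mathbb Z\to\mathbb R^3$ with $|T|=1$ almost everywhere. We use the uniform topology. Its *shape* is its class modulo translations, rotations and shifts of $s$.

Put $\sigma^2=1/(2\beta)$. The weight $e^{-\beta E}$ is that of Brownian motion on $S^2$,
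$$dT=dN-\sigma^2T\,ds,\qquad d\langle N_i,N_j\rangle=\sigma^2(\delta_{ij}-T_iT_j)\,ds, \tag{2-1}$$
where $N$ is a martingale. Let $\mathcal W$ be its law on $\Omega=C([0,L];S^2)$, with $T(0)$ uniform. We impose closure through the sets
$$\Omega_\varepsilon=\Big\{|T(L)-T(0)|<\varepsilon,\ \Big|\int_0^LT\,ds\Big|<\varepsilon\Big\}.$$

We shall use the following remark. If $T\in\Omega$ is not constant, the variations $\delta T=\xi\times T$, with $\xi$ smooth and $\xi(0)=0$, move $(T(L),\int T)$ in all five directions. Indeed, a vector orthogonal to $\int\xi\times T$ for all compactly supported $\xi$ is everywhere parallel to $T$.

**Lemma 1.** *As $\varepsilon\to0$, the measures $\frac{3}{4\pi^2\varepsilon^5}\mathcal W|_{\Omega_\varepsilon}$ converge weakly to $\mathcal Z\mu$. Here $0<\mathcal Z<\infty$, and $\mu$ is a probability measure on closed elasticas modulo translations. It is invariant under rotations and shifts, and on each arc of length $L/2$ it has a bounded density with respect to $\mathcal W$. Almost surely $X$ is embedded and $T$ is nowhere differentiable. The Hölder norms of $T$ of exponent below $1/2$ have all moments.*

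*Proof.* The diffusion $(T,X)$ on $S^2\times\mathbb R^3$ has generator $\frac{\sigma^2}2\nabla_T^2+T\cdot\nabla_X$. The first two brackets of the rotation fields with $T\cdot\nabla_X$ span the $X$-directions, so Hörmander's theorem gives a smooth transition density $q_s$. By Euclidean invariance and $|X(s)-X(0)|\le s$, it is bounded, locally uniformly in $s>0$.

Put $\mathcal Z=q_L((n,0),(n,0))$, which does not depend on $n\in S^2$. A hypoelliptic density is positive at the endpoint of any control where the endpoint map is a submersion [18]. The remark above, applied to a great circle, gives $\mathcal Z>0$.

Take $X(0)=0$. On $[0,s]$, $s<L$, the densities of our measures with respect to $\mathcal W$ converge boundedly to $q_{L-s}((T(s),X(s)),(T(0),0))$. Reversal of $s$ preserves $\mathcal W$ and $\Omega_\varepsilon$, so the family is tight and therefore converges. The finite dimensional distributions of the limit are cyclic products of $q$, which gives the invariances. The bounded densities on arcs give the assertions about $T$.

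Finally, $X$ is locally injective because $T$ is continuous. For parameters at distance at least a fixed $\delta>0$, we have $\mu(|X(s)-X(s')|<2\eta)\le C\eta^3$. A union bound over a grid of $O(\eta^{-2})$ pairs excludes double points. ∎

We take $\mathcal Z$ and $\mu$ as the definitions of the partition function, with rigid motions factored out, and of the Gibbs measure.

### 2.2. Spectral curve and Darboux transformations

Identify $\mathbb R^3$ with the imaginary quaternions, and embed $\mathbb H$ in $M_2(\mathbb C)$ so that the unit quaternions form $SU(2)$. Then $\det p=|p|^2$. Quaternion conjugation $p\mapsto p^*$ is extended complex linearly. An entire matrix function is *real* if it takes values in $\mathbb H$ on $\mathbb R$.

Define
$$\Phi'=\lambda T\Phi,\quad\Phi(0,\lambda)=1,\qquad M(\lambda)=\Phi(L,\lambda)=\Delta(\lambda)+P(\lambda), \tag{2-2}$$
where $\Delta=\frac12\operatorname{tr}M$. These functions are real, and $\det P=-P^2=1-\Delta^2$. Also
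$$\|\Phi(s,\lambda)\|\le\exp\Big(|\operatorname{Im}\lambda|\int_0^s|T|\Big). \tag{2-3}$$
The discriminant $\Delta$ depends only on the shape. Expansion in iterated integrals shows that $\Phi$ is continuous under uniform convergence of 1-Lipschitz curves.

We use four standard facts [19]. Let $f\not\equiv0$ be entire of exponential type $\tau$, real and polynomially bounded on $\mathbb R$.

- **(E1)** If $|f|\le C$ on $\mathbb R$, then $|f(\lambda)|\le Ce^{\tau|\operatorname{Im}\lambda|}$.
- **(E2)** $y^{-1}\log|f(iy)|\to\tau$ as $y\to\infty$ outside a set of density zero.
- **(E3)** $f$ has $(2\tau/\pi+o(1))r$ zeros in $|\lambda|<r$.
- **(E4)** An entire quotient of functions of exponential type has exponential type.

For real matrix functions we apply them to the four quaternion components.

**Lemma 2.** *If $T$ is continuous and periodic, then $\Delta$ has type exactly $L$.*

*Proof.* The upper bound is (2-3). Choose a smooth periodic unit field $n$ with $n\cdot T\ge1-\delta$. For a solution of $\psi'=iyT\psi$ in $\mathbb C^2$, put $Q=\langle in\psi,\psi\rangle$, so that $Q\le|\psi|^2$. For large $y$,
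$$Q'=\langle in'\psi,\psi\rangle+2y(n\cdot T)|\psi|^2\ge(2y(1-\delta)-C_\delta)\,Q .$$
Start with $Q(0)>0$ and integrate over many periods. The spectral radius of $M(iy)$ is then at least $\exp\big(((1-\delta)y-C_\delta/2)L\big)$. Since $\delta$ is arbitrary, the claim follows. ∎

Call $\Delta$ *regular* if it has type $L$ and all zeros of $1-\Delta^2$ other than $\lambda=0$ are simple. These zeros are not real, because $1-\Delta^2\ge0$ on $\mathbb R$. By (E3) there are infinitely many of them, so the spectral curve $\zeta+\zeta^{-1}=2\Delta(\lambda)$ has infinite genus.

Now let $z=a+ib$ with $b>0$, and write $1/z=\alpha-i\rho$, so that $\rho>0$. Given a line $e\subset\mathbb C^2$, let $p(s)$ be the quaternion that acts as $1/z$ on $\Phi(s,z)e$. It has the form $p=\alpha+\rho v$ with $v(s)\in S^2$.

Differentiate $p\psi=\psi/z$ along a solution of $\psi'=zT\psi$. Since only the zero quaternion kills a nonzero vector, we get
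$$p'=T-\tilde T,\qquad \tilde T=pTp^{-1}. \tag{2-4}$$
Consequently $B(s,\lambda)=1-\lambda p(s)$ satisfies $B'=\lambda(\tilde TB-BT)$, and
$$\tilde\Phi(s)=B(s)\Phi(s)B(0)^{-1},\qquad \det B=(1-\alpha\lambda)^2+\rho^2\lambda^2. \tag{2-5}$$

If $e$ is an eigenline of $M(z)$, then $p$ is periodic. The *Darboux transform* $\tilde X=X-\rho v$ is then a closed elastica with tangent $\tilde T$. Its monodromy is $BMB^{-1}$, where $B=B(0,\cdot)$, so it has the same $\Delta$.

The kernel of $B(z)$ is $e$, and the range of $B^*(z)$ is $e$. Since $B^{-1}=B^*/\det B$, we have a division rule:

**(D)** If $G$ is real and $G(z)e=0$, then $GB^{-1}$ is entire.

The possible pole at $\bar z$ is removed by reality.

Suppose that $\Delta$ is regular. Then $P(z)\ne0$ for $\operatorname{Im}z>0$, since otherwise $\det P$ would have a multiple zero. Each point $w=(z,\zeta)$ of
$$\Sigma=\{(z,\zeta):\ \operatorname{Im}z>0,\ \zeta+\zeta^{-1}=2\Delta(z)\}$$
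therefore determines exactly one eigenline $e_w(X)$, with eigenvalue $\zeta$. We obtain a factor $B_w$ and a transform $D_wX$, continuous in $(w,X)$.

The quaternion $p^*$ solves (2-4) for $\tilde T$ and leads back to $T$. Its line is the range of $B(z)$, on which the new monodromy has eigenvalue $\zeta^{-1}$. Thus $D_w^{-1}=D_{\hat w}$, where $\hat w=(z,\zeta^{-1})$.

The maps $D_w$ commute. For $z\ne z'$, the two orders of composition give two products $C,C'$ of factors. Both are quadratic in $\lambda$, equal $1$ at $0$, and kill $e_w$ at $z$ and $e_{w'}$ at $z'$. By (D), $C'C^{-1}$ is entire and bounded, so $C=C'$. This holds at every $s$, and the linear coefficient of $C$ gives the total displacement of the curve. For $z=z'$ the two maps are equal or mutually inverse.

We denote by $\Gamma$ the abelian group generated by the $D_w$.

### 2.3. The isospectral tori

Fix a regular $\Delta$, and let $K_\Delta$ be the set of all shapes with this discriminant. It is compact. Indeed, after translation any sequence has a subsequence converging to a closed 1-Lipschitz curve with the same $\Delta$. By (2-3) the limit satisfies $\int|T|\ge L$, so it has unit speed.

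An *intertwiner* from $X$ to $Y$ is a real function $G\not\equiv0$ of exponential type, bounded on $\mathbb R$, such that $GM_X=M_YG$. By (E1), intertwiners of bounded type and bounded modulus on $\mathbb R$ form a normal family.

**Lemma 3.** *Let $X,Y$ have discriminant $\Delta$. If an intertwiner $U$ from $X$ to $Y$ has $|U|=1$ on $\mathbb R$, then $X$ and $Y$ have the same shape.*

*Proof.* Let $\tau$ be the type of $U$. Take $\lambda=iy$, with $y\to\infty$ outside the exceptional sets in (E2) for $\Delta$, $U$ and $\Phi_Y(\pm\tau)U$. Write $f\approx g$ if $\log(f/g)=o(y)$.

The larger eigenvalue of $M$ satisfies $|\zeta|\approx e^{Ly}$, while $\|M\|\le e^{Ly}$. Hence the spectral projections
$$(M-\zeta^{\mp1})/(\zeta^{\pm1}-\zeta^{\mp1})$$
have norm $\approx1$, at every base point of either curve. For unit eigenvectors $\psi_\pm$, apply (2-3) on $[0,s]$ and on $[s,L]$, in both directions. This gives
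$$|\Phi(s)\psi_\pm|\approx e^{\pm sy} \tag{2-6}$$
for $0\le s\le L$, and then for every fixed real $s$ by periodicity.

Write $U\psi^X_\pm=u_\pm\psi^Y_\pm$. Since $\det U=1$, we have $|u_+u_-|\approx1$. Also $\max|u_\pm|\approx\|U\|\approx e^{\tau y}$. Along a sequence of values of $y$, therefore, $|u_\pm|\approx e^{\pm\tau'y}$ with a fixed $\tau'\in\{\tau,-\tau\}$.

By (2-6), $\Phi_Y(-\tau')U$ has norm $\approx1$ along this sequence. It has type zero by (E2), so by (E1) it is a constant unit quaternion. After shifting and rotating $Y$, we may assume $M_X=M_Y$.

Now fix $s$ and put $V=\Phi_Y(s)\Phi_X(s)^{-1}$. It maps $\Phi_X(s)\psi_\pm$ to $\Phi_Y(s)\psi_\pm$. By (2-6) and the bound on the projections, $\|V(iy)\|\approx1$ outside a set of density zero. So $V$ is constant, equal to $V(0)=1$. Hence $T_X=T_Y$. ∎

**Theorem 1.** *For regular $\Delta$, the uniform closure $J_\Delta$ of $\Gamma$ among the maps of $K_\Delta$ is a compact group isomorphic to $\mathbb T^\infty=(\mathbb R/\mathbb Z)^{\mathbb N}$. It acts freely and transitively on $K_\Delta$. In particular, the flat measure $d\theta$ is the only $\Gamma$-invariant probability measure on $K_\Delta$.*

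*Proof. Step 1: $\Gamma$ is equicontinuous.* Let $G$ be an intertwiner from $X$ to $Y$. Then $G(z)$ maps $e_w(X)$ into $e_w(Y)$. By (D), $B_w^YG(B_w^X)^{-1}$ is an intertwiner from $D_wX$ to $D_wY$. It has the same type as $G$, and the same modulus on $\mathbb R$.

By compactness, it suffices to prove the following. If $X_n,Y_n\to X$, $\gamma_n\in\Gamma$, and (after translations) $\gamma_nX_n\to X_\infty$ and $\gamma_nY_n\to Y_\infty$, then $X_\infty$ and $Y_\infty$ have the same shape.

Since $P_{X_n}^2=P_{Y_n}^2$ is scalar, $P_{X_n}+P_{Y_n}$ is an intertwiner from $X_n$ to $Y_n$ for large $n$. Its type is at most $L$ and its modulus on $\mathbb R$ is at most $2$. Transport it along $\gamma_n$ as above and pass to a subsequential limit. We obtain an intertwiner $G$ from $X_\infty$ to $Y_\infty$ with $\det G=4(1-\Delta^2)$. Put
$$U=\tfrac12GP_{X_\infty}^{-1}=-\frac{GP_{X_\infty}}{2(1-\Delta^2)} .$$
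Then $|U|=1$ on $\mathbb R$, so $U$ has no real pole.

At a non-real zero $z$ of $1-\Delta^2$, the matrix $P_{X_\infty}(z)$ is nilpotent and nonzero. Its range is the only eigenline of $M_{X_\infty}(z)$. The kernel of $G(z)$ is a nonzero invariant subspace, so it contains this line. The numerator of $U$ thus vanishes at the simple zero $z$, and $U$ is entire. Lemma 3 applies, by (E4).

*Step 2: orbits are dense and $K_\Delta$ is path connected.* Let $X,Y$ have discriminant $\Delta$. For some $u\in\mathbb H$ the function $P_Yu+uP_X$ is not identically zero, and it is then an intertwiner from $X$ to $Y$. Dividing by a power of $\lambda$, we get an intertwiner $G$ with $G(0)\ne0$.

List the zeros of $f=\det G$ in the upper half plane, with multiplicity, as $z_j=1/(\alpha_j-i\rho_j)$. Since $f$ has exponential type, $\sum\rho_j^2\le\sum|z_j|^{-2}<\infty$. We shall push these zeros, one at a time, to the real axis or to infinity.

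The kernel of $G(z_1)$ contains an eigenline $e_w(X)$. By (D), $G=G_1B_w$, where $G_1$ is an intertwiner from $X_1=D_wX$ to $Y$. For $0<r\le\rho_1$, choose a continuous path $w(r)\in\Sigma$ above the points $1/(\alpha_1-ir)$, starting at $w(\rho_1)=\hat w$. Put
$$X(r)=D_{w(r)}X_1,\qquad G(r)=G_1\,(B^{X_1}_{w(r)})^* .$$
Then $G(r)$ is an intertwiner from $X(r)$ to $Y$, and $(X(\rho_1),G(\rho_1))=(X,G)$. Its determinant is
$$\det G(r)=f(\lambda)\,\frac{(1-\alpha_1\lambda)^2+r^2\lambda^2}{(1-\alpha_1\lambda)^2+\rho_1^2\lambda^2}.$$
Thus neither the type nor the modulus on $\mathbb R$ increases. As $r\to0$, we have $X(r)\to X_1$ and $G(r)\to(1-\alpha_1\lambda)G_1$.

Repeat the construction with $z_2,z_3,\dots$. We obtain a continuous path in the orbit $\Gamma X$, parametrized by $[0,\infty)$, together with a normal family of intertwiners to $Y$. (The path is eventually constant if the list of zeros is finite.) The determinants converge locally uniformly to
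$$f_\infty=f\prod_j\frac{(1-\alpha_j\lambda)^2}{(1-\alpha_j\lambda)^2+\rho_j^2\lambda^2}.$$
This function is nonnegative on $\mathbb R$, positive at $0$, and has only real zeros. Hence $f_\infty=g^2$ for a real entire function $g$ of exponential type.

Let $(X_\infty,G_\infty)$ be any limit point. Then $G_\infty/g$ has modulus one on $\mathbb R$ and is therefore entire. By (E4) and Lemma 3, $X_\infty$ has the shape of $Y$. So the path converges to $Y$ in $K_\Delta$.

*Step 3: the group.* By Step 1 and the Arzelà–Ascoli theorem, $J_\Delta$ is a compact metrizable abelian group. By Step 2 it acts transitively. A faithful transitive action of an abelian group is free, so $J_\Delta$ is homeomorphic to $K_\Delta$ and is path connected. A compact metrizable path connected abelian group is a product of at most countably many circles [20, Chapter 8]. An invariant probability measure for $\Gamma$ is invariant for $J_\Delta$, hence is Haar measure.

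*Step 4: the dimension is infinite.* Take $n$ disjoint closed discs in the upper half plane that contain no zero of $1-\Delta^2$, and a branch of $\zeta$ over each. We show that
$$(z_1,\dots,z_n)\mapsto D_{w_1}\cdots D_{w_n}X$$
is injective from the product of the discs to $K_\Delta$.

Suppose that $(z_j)$ and $(z_j')$ give the same shape, and let $C,C'$ be the corresponding products of factors. The two monodromies are conjugate by $V=u\Phi(s_0)$, where $u$ is a unit quaternion and $|s_0|\le L/2$. Therefore $A=C'^*VC$ commutes with $M_X$.

At each non-real zero $z$ of $1-\Delta^2$, the traceless part $A_0(z)$ commutes with the nonzero nilpotent matrix $P_X(z)$. Hence $\det A_0(z)=0$. But $\det A_0$ has type at most $L$, whereas $1-\Delta^2$ has type $2L$. By (E3), $\det A_0\equiv0$, and by reality $A_0\equiv0$.

So $A$ is scalar, and $\det C\det C'=\det A$ is the square of an entire function. This forces $z_j=z_j'$ for all $j$. Thus $K_\Delta$ contains cells of every dimension. ∎

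### 2.4. The spectral curve of a thermal elastica

Call $\delta T=\xi\times T$ an *admissible variation* if $\xi$ is smooth, has compact support in $(0,L)$, and $\int\delta T=0$.

**Lemma 4.** *Let $T_0\in\Omega$ be the tangent of a closed elastica, with $T_0(L)=T_0(0)$. Let $f$ be a real $C^1$ function near $T_0$ in $C([0,L];\mathbb R^3)$. If $df$ is nonzero on an admissible variation at $T_0$, then $\mu(\mathcal U\cap\{f=0\})=0$ for some neighbourhood $\mathcal U$ of $T_0$.*

*Proof.* Let $c(T)\in\mathbb R^5$ consist of $\int T$ and the projection of $T(L)-T(0)$ to $T_0(0)^\perp$. For $t\in\mathbb R^6$, let $g_t(s)\in SO(3)$ be the rotation generated by $\sum t_i\xi_i(s)$. By the hypothesis and the remark in §2.1, we can choose the $\xi_i$ so that
$$t\mapsto(f,c)(g_tT)$$
has invertible differential at $t=0$, $T=T_0$. This map is then uniformly bi-Lipschitz for $t$ in a small ball and $T$ near $T_0$. Shrink the ball and choose an open $\mathcal U\ni T_0$ so that $g_tT\in\mathcal U$ implies that $T$ is this near.

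Girsanov's theorem gives $\mathcal W(S)=\int1_S(g_tT)\Lambda_t\,d\mathcal W$ for Borel sets $S$. The exponent of $\Lambda_t$ is a bounded term plus the integral of a smooth deterministic function against the martingale $I=\int T\times dN$. Integration by parts gives $\sup_t\Lambda_t\le Ce^{C\sup|I|}$. This is integrable because $I$ has bounded quadratic variation.

Averaging over the ball, we obtain
$$\mathcal W(\mathcal U\cap\{|f|<\eta\}\cap\Omega_\varepsilon)\le C\eta\,\varepsilon^5 .$$
The set $\mathcal U\cap\{|f|<\eta\}$ is open, so its $\mu$-measure is at most $C\eta$ by Lemma 1. Let $\eta\to0$. ∎

**Lemma 5.** *The discriminant is $\mu$-almost surely regular, and its law has no atoms.*

*Proof.* The type is $L$ by Lemma 2. Let $T$ be the nowhere differentiable tangent of a closed elastica, and let $z\ne0$. We first claim that the matrices
$$M^{-1}\delta M(z)=z\int_0^L\Phi^{-1}\,\delta T\,\Phi\,ds,\qquad\delta T\text{ admissible}, \tag{2-7}$$
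span $\mathfrak{sl}_2(\mathbb C)$ over $\mathbb C$.

Otherwise there is a nonzero $Q=\Phi Q_0\Phi^{-1}$, with values in $\mathbb C^3$, such that $\int Q\cdot\delta T=0$ for all admissible variations. It solves $Q'=2zT\times Q$. By Lagrange multipliers, $T\times(Q-c_0)\equiv0$ for a constant $c_0\in\mathbb C^3$. The real and imaginary parts of $Q-c_0$ are thus $C^1$ multiples of $T$. Since $T$ is nowhere differentiable, they vanish. Then $T\times c_0\equiv0$, so $Q=c_0=0$. This contradiction proves the claim.

Now let $z_0\ne0$ be a multiple zero of $1-\Delta^2$ for such a $T=T_0$. Then $\Delta(z_0)=\pm1$ and $\partial_\lambda\Delta(z_0)=0$. There are two cases.

*Suppose $P(z_0)\ne0$.* Let $m\ge2$ be the order of the zero of $\Delta\mp1$. The simple zero $z_0$ of $\partial_\lambda^{m-1}\Delta$ continues analytically to a zero $z(T)$. Every nearby pair $(T,z)$ at which $\Delta\mp1$ vanishes to order $m$ satisfies
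$$F(T):=\Delta_T(z(T))\mp1=0 .$$
At $T_0$ we have $dF=\frac12\operatorname{tr}(P\,M^{-1}\delta M)(z_0)$. By the claim, this is nonzero on some admissible variation.

*Suppose $P(z_0)=0$.* Let $m$ be the order of this zero, and choose a component $P_1$ that vanishes to exactly this order. Continue the simple zero of $\partial_\lambda^{m-1}P_1$ to $z(T)$. Every nearby pair at which $P$ vanishes to order $m$ satisfies
$$F(T):=P_T(z(T))=0 .$$
At $T_0$ we have $dF=\pm M^{-1}\delta M(z_0)+\partial_\lambda P(z_0)\,\delta z$. The last term stays in one complex line, so again $dF$ is nonzero on some admissible variation.

In either case Lemma 4 applies to a real component of $F$. For each case and each $m$, countably many such neighbourhoods cover all the pairs $(T_0,z_0)$. Hence multiple zeros occur with probability zero.

Finally, given a regular $\Delta_0$, fix a real $\lambda_0\neq0$. Then $P(\lambda_0)\ne0$ for every curve with discriminant $\Delta_0$. Lemma 4 and the claim, applied to $\Delta(\lambda_0)-\Delta_0(\lambda_0)$, show that $\mu(\Delta=\Delta_0)=0$. ∎

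### 2.5. Evaluation of the partition function

Fix $z=a+ib$ with $b>0$. If $\Delta(z)\notin[-1,1]$, let $D_z$ be the Darboux transformation defined by the eigenvalue with $|\zeta|>1$. Otherwise let $D_z$ be the identity. This definition also makes sense for paths $T\in\Omega$ that are not closed.

**Lemma 6.** *$D_z$ preserves $\mu$.*

*Proof.* First let $v(0)\in S^2$ be arbitrary, and put $h=T\cdot v=\tilde T\cdot v$. Using $p^{-1}=a-bv$, we can write (2-4) in two ways:
$$v'=2b(T-hv)+2a\,T\times v=-2b(\tilde T-hv)+2a\,\tilde T\times v. \tag{2-8}$$
The map $\varphi_T:v(0)\mapsto v(L)$ is the Möbius transformation given by $M(z)$. By the first form, it multiplies lengths by $\exp(-2b\int h)$. The second form says that $v(L)=-\varphi_{\tilde T}(-v(0))$.

From (2-4) we also get
$$[p'p^{-1},\tilde T]=-2(p^{-1}+\tilde Tp^{-1}\tilde T)=4b(v-h\tilde T).$$
Therefore
$$d\tilde T=p\,\big(dT+4b(v-hT)\,ds\big)\,p^{-1}. \tag{2-9}$$

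Let $\mathbf E$ denote expectation for $T$ with law $\mathcal W$ and an independent uniform $v(0)$. By (2-9) and Girsanov's theorem, $\tilde T$ is a Brownian motion under the density
$$\Lambda=\exp\Big(-\frac{4b}{\sigma^2}\int v\cdot dN-\frac{8b^2}{\sigma^2}\int(1-h^2)\,ds\Big).$$
Since $dh=v\cdot dN-\sigma^2h\,ds+2b(1-h^2)\,ds$, this density simplifies to
$$\Lambda=\exp\Big(-8\beta b\,\big(h(L)-h(0)\big)-4b\int_0^Lh\,ds\Big). \tag{2-10}$$
The pair $(\tilde T(0),v(0))$ is uniform on $S^2\times S^2$. Hence, for bounded Borel $F$,
$$\mathbf E[\Lambda F(\tilde T,v(0))]=\mathbf E[F(T,v(0))] .$$

Let $F_0$ be bounded and continuous on $\Omega$, and zero whenever $\Delta(z)$ is within a fixed distance of $[-1,1]$. Take $F$ to be $F_0(T)$ times the indicator that $\varphi_T$ expands at $-v(0)$ and moves this point by less than $\eta$. Writing $v_0=v(0)$ and using the second form of (2-8), we find
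$$\mathbf E\big[\Lambda F_0(\tilde T);\ |\varphi_Tv_0-v_0|<\eta,\ \varphi_T\text{ contracts at }v_0\big]
=\mathbf E\big[F_0(T);\ |\varphi_Tv_0-v_0|<\eta,\ \varphi_T\text{ expands at }v_0\big].$$

Divide by $\eta^2$ and let $\eta\to0$. The attracting and repelling fixed points of $\varphi_T$ have multipliers $\zeta^{-2}$ and $\zeta^2$. So the two sets of $v_0$ have areas asymptotic to
$$\frac{\pi\eta^2}{|1-\zeta^{-2}|^2}=\frac{\pi\eta^2|\zeta|^4}{|1-\zeta^2|^2}\qquad\text{and}\qquad\frac{\pi\eta^2}{|1-\zeta^2|^2}.$$

These estimates are uniform on the support of the integrands. Indeed, $M(z)$ is bounded, and on the left side $\Delta_{\tilde T}(z)-\Delta_T(z)=O(\eta)$. The latter follows from (2-5) on a circle around $z$ and the maximum principle. Thus $\varphi_T$ stays in a compact set of loxodromic maps.

At the attracting fixed point, $\exp(-4b\int h)=|\zeta|^{-4}$. This exactly cancels the extra factor in the first area. Since $D_z$ preserves $\zeta$, the common factor $|1-\zeta^2|^{-2}$ can be absorbed in $F_0$. We conclude that
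$$\int e^{-8\beta b\,(T(L)-T(0))\cdot v(0)}F_0(D_zT)\,d\mathcal W=\int F_0\,d\mathcal W, \tag{2-11}$$
where $v(0)$ is now the attracting fixed point. This is an equality of measures on $\{\Delta(z)\notin[-1,1]\}$, so we may multiply $F_0$ by $1_{\Omega_\varepsilon}$.

Because $p(L)=p(0)$, the map $D_z$ preserves $\int T$ and $|T(L)-T(0)|$. It therefore preserves $\Omega_\varepsilon$, where the exponential in (2-11) is $1+O(\varepsilon)$. The function $F_0\circ D_z$ is bounded and continuous. Lemma 1 now gives $\int F_0\circ D_z\,d\mu=\int F_0\,d\mu$. On the remaining set $D_z$ is the identity. ∎

Let $\mathcal Z(d\Delta)$ be the image of $\mathcal Z\mu$ under $X\mapsto\Delta$, and let $\mu_\Delta$ be the conditional law given $\Delta$. We can now prove the main result.

**Theorem 2.** *Let $\beta,L>0$. The measure $\mathcal Z(d\Delta)$ has no atoms and is carried by regular discriminants. For almost every $\Delta$, the law of the shape under $\mu_\Delta$ is the flat measure on $K_\Delta\cong\mathbb T^\infty$. That is, for every bounded Borel function $O$ of the shape,*
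$$\mathcal Z\int O\,d\mu=\int\mathcal Z(d\Delta)\int_{K_\Delta}O\,d\theta. \tag{2-12}$$
*The tori $K_\Delta$ are the ergodic components of the Darboux transformations.*

*Proof.* The first assertion is Lemma 5. Fix a countable dense set of $z$ in the upper half plane. By Lemma 6 and uniqueness of conditional laws, for almost every $\Delta$ all these $D_z$ preserve $\mu_\Delta$.

The set $\Delta^{-1}([-1,1])$ is nowhere dense. Hence the points $(z,\zeta^{\pm1})$, with $z$ in our countable set and $|\zeta|>1$, are dense in $\Sigma$. By continuity every $D_w$ preserves $\mu_\Delta$, and Theorem 1 identifies the law of the shape. The same countably many maps generate a dense subgroup of $J_\Delta$, which acts ergodically. ∎

The remaining measure $\mathcal Z(d\Delta)$ is determined by its moments, since $|\Delta|\le1$ on $\mathbb R$. These are given by the Feynman–Kac formula. For real $\lambda_1,\dots,\lambda_n$,
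$$\int\prod_{l=1}^n\Delta(\lambda_l)\,\mathcal Z(d\Delta)=\lim_{\eta\downarrow0}\frac1{2^n4\pi}\int\frac{d^3k}{(2\pi)^3}\,e^{-\eta|k|^2}\operatorname{Tr}\exp L\Big(\frac{\nabla_T^2}{4\beta}+ik\cdot T+\sum_l\lambda_lT^{(l)}\Big). \tag{2-13}$$
The trace is over $L^2(S^2)\otimes(\mathbb C^2)^{\otimes n}$, and $T^{(l)}$ is the quaternion $T$ acting on the $l$-th factor $\mathbb C^2$. Indeed, the trace is the integral of $e^{ik\cdot\int T}\prod_l2\Delta(\lambda_l)$ over Brownian loops in $S^2$. The $k$-integral produces a Gaussian approximation to $\delta(\int T)$, and the limit is taken as in Lemma 1. The case $n=0$ is the familiar Fourier representation of $\mathcal Z$.

### 2.6. The NLS and CMKdV flows

We now regard curves modulo shifts of $s$ only, with the complete metric
$$d(X,Y)=\min_{s_0}\sup_s|X(s)-Y(s+s_0)| .$$
For a smooth vector field $A$ with $\omega=\operatorname{curl}A$, and a smooth motion of closed curves,
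$$\frac d{dt}\oint A\cdot dX=\oint\omega\cdot(\partial_tX\times T)\,ds. \tag{2-14}$$
For the two motions (1-3), integration by parts turns the right side into
$$\mathcal L_2=-\oint T\cdot(T\cdot\nabla)\omega\;ds,\qquad \mathcal L_3=-\oint\big((T\cdot\nabla)\omega\big)\cdot(T\times\circ\,dT), \tag{2-15}$$
respectively. The divergent term $|T'|^2T$ has disappeared because it is tangential. Under $\mu$, the Stratonovich integral $\mathcal L_3$ is defined arc by arc through Lemma 1, and it has all moments.

It suffices to test with $A$ equal to a constant vector times $e^{ik\cdot x}$. We collect these tests in
$$j(X)=\oint e^{ik\cdot X}dX\ \in\ \mathcal H=L^2(\mathbb R^3,e^{-|k|^2}dk;\mathbb C^3),$$
and write $\mathcal L_mj$ for the corresponding expressions (2-15). Define maps $S_m=D_z$ and time steps $\delta_m$ by
$$m=2:\ \ z=\frac{1+i}{2\rho},\ \ \delta_2=\frac{\rho^2}2;\qquad\quad m=3:\ \ z=\frac i\rho,\ \ \delta_3=\frac{\rho^3}{12}.$$
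Thus $\alpha=\rho$ in the first case and $\alpha=0$ in the second.

**Lemma 7.** *For $m=2,3$ and small $\rho$,*
$$\int\big\|\delta_m^{-1}(j\circ S_m-j)-\mathcal L_mj\big\|_{\mathcal H}^2\,d\mu\le C\rho^{2/5}.$$

*Proof.* All constants below are polynomially bounded in $k$. By Lemma 1, the $C^{9/20}$ norm of $T$ is at most $\rho^{-1/20}$ outside an event whose probability is smaller than every power of $\rho$. That event contributes negligibly.

On its complement, mollify $T$ at scale $\rho$ and normalize. We get a unit field $n$ with $|T-n|\le C\rho^{2/5}$ and $|n'|\le C\rho^{-3/5}$. By (2-8),
$$(n\cdot v)'\ge2b\big(1-(n\cdot v)^2\big)-C\rho^{-3/5}|v-n|,\qquad b\ge\frac1{2\rho}.$$
So the cap $|v-n|\le C_1\rho^{2/5}$ is forward invariant for a large constant $C_1$. In it $h\ge1/2$, so solutions approach each other at least like $e^{-bs}$. The attracting periodic solution therefore exists and lies in the cap. With $u=T-v$,
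$$|u|\le C\rho^{2/5},\qquad|v'|\le C\rho^{-3/5}. \tag{2-16}$$

Put $Y=X-\rho v/2$. Then $Y'=(T+\tilde T)/2$, and (2-4) gives $v\times Y'=-\alpha v'/2$. Apply (2-14) to the family $Y+rv$, which runs from $X$ to $\tilde X$:
$$\oint A\cdot d\tilde X-\oint A\cdot dX=\int_{-\rho/2}^{\rho/2}dr\oint\omega(Y+rv)\cdot\Big(\frac\alpha2v'-r\,v\times v'\Big)ds. \tag{2-17}$$

For $m=2$, integrate the first term by parts in $s$. By (2-16) it equals $\delta_2(\mathcal L_2+O(\rho^{2/5}))$. The second term is $O(\rho^3\sup|v'|)$, because $\int r\,dr=0$. This proves the case $m=2$.

For $m=3$, Taylor expansion in $r$ shows that (2-17) equals
$$\delta_3\Big(-\oint\big((v\cdot\nabla)\omega\big)(X)\cdot(v\times v')\,ds+O(\rho^{2/5})\Big).$$
We must compare this integral with $\mathcal L_3$. Insert a smooth partition of unity, each member $\chi$ of which is supported in the interior of an arc of length $L/2$. On this arc, replace $v$ by the solution that starts at $T$ at the initial point. The error on the support of $\chi$ is exponentially small. The new solution is adapted and still satisfies (2-16). By Lemma 1 we may estimate under $\mathcal W$.

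Put $f(s,v)=\chi(s)\big((v\cdot\nabla)\omega\big)(X(s))\times v$, and let $f_v$ be its derivative in $v\in\mathbb R^3$. Apply Itô's formula to
$$\Theta=f(s,v)\cdot u+\tfrac12\big(f_v(s,v)u\big)\cdot u,$$
which vanishes at both ends of the arc. The terms containing $v'$ are
$$-f\cdot v'+\tfrac12\big[(f_vv')\cdot u-(f_vu)\cdot v'\big]+O(|u|^2|v'|).$$
Here $v'=(2/\rho)(u+\frac12|u|^2v)$, so they equal $-f\cdot v'+O(|u|^3/\rho)$. The remaining terms are
$$f(s,T)\circ dT+O(|u|)\cdot dN+O(|u|)\,ds .$$
Hence
$$\int f(s,v)\cdot dv-\int f(s,T)\circ dT=\int O(|u|)\cdot dN+\int O\big(|u|+|u|^3/\rho\big)\,ds .$$
By (2-16) and the Itô isometry, the right side has $L^2$ norm $O(\rho^{1/5})$. Sum over $\chi$ and integrate in $k$. ∎

**Theorem 3.** *For almost every $\Delta$ the following statements hold.*

*(i) For $m=2,3$ and every $t\in\mathbb R$, the iterates $S_m^{\lfloor t/\delta_m\rfloor}X$ with $\rho=2^{-n}$ converge in $\mu_\Delta$-probability, as $n\to\infty$, to a curve $\Psi_m^tX$.*

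*(ii) The maps $\Psi_2^t$ and $\Psi_3^t$ form commuting one-parameter groups that preserve $\mu_\Delta$. They solve (1-3) in the weak sense: for each $t$, almost surely,*
$$j(\Psi_m^tX)=j(X)+\int_0^t(\mathcal L_mj)(\Psi_m^{t'}X)\,dt'. \tag{2-18}$$

*(iii) On $K_\Delta\cong\mathbb T^\infty$ they act as linear flows $\theta\mapsto\theta+t\,\nu_m(\Delta)$.*

*In particular, both motions preserve the Gibbs measure, and the shape is almost periodic in time.*

*Proof.* The bounds in Lemma 7 are summable along $\rho=2^{-n}$. So for almost every $\Delta$ the errors tend to zero in $L^2(\mu_\Delta)$. Fix such a $\Delta$ that is also regular and for which $\mu_\Delta$ is $\Gamma$-invariant and carried by embedded curves. Fix $m$, and write $S_n,\delta_n$ for the map and time step with $\rho=2^{-n}$.

Consider the Hilbert space of $\mathcal H$-valued functions of the curve that satisfy $F(X+x)=e^{ik\cdot x}F(X)$, with squared norm $\int\|F\|_{\mathcal H}^2\,d\mu_\Delta$. The operators $U_nF=F\circ S_n$ are commuting unitaries on it. Put $A_n=(U_n-1)/\delta_n$, so that $A_nj\to\mathcal L_mj$.

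For $t\ge0$ the operators $e^{tA_n}$ are commuting contractions. Therefore
$$\|e^{tA_n}j-e^{tA_{n'}}j\|\le t\,\|A_nj-A_{n'}j\| .$$
Chernoff's inequality [21] states that $\|U^lF-e^{l(U-1)}F\|\le\sqrt l\,\|UF-F\|$ for a contraction $U$. It gives
$$\|U_n^{\lfloor t/\delta_n\rfloor}j-e^{tA_n}j\|\le(\sqrt{t\delta_n}+\delta_n)\,\|A_nj\| .$$
Hence $U_n^{\lfloor t/\delta_n\rfloor}j$ converges. Negative times follow by unitarity and commutativity.

To pass from $j$ to the curves, let $\mathcal C$ be a compact set of embedded curves with centroid $0$. We claim that for $X_n,Y_n\in\mathcal C+\mathbb R^3$,
$$\|j(X_n)-j(Y_n)\|_{\mathcal H}\to0\quad\text{implies}\quad d(X_n,Y_n)\to0 .$$
Translate so that $X_n\in\mathcal C$. The norm of $j$ is bounded below on $\mathcal C$, whereas $j(Y+x)\to0$ weakly as $|x|\to\infty$, uniformly for $Y\in\mathcal C$. So the $Y_n$ stay bounded. Any pair of limit curves has the same $j$, hence the same oriented image, and the two curves differ by a shift. This proves the claim.

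Every iterate has law $\mu_\Delta$ modulo translations, and $\mathcal C$ can be chosen with measure arbitrarily close to one. The iterates are therefore Cauchy in probability, which proves (i).

For measure preserving maps, convergence in probability respects composition, preserves the measure, and implies strong convergence of the composition operators. The group law and commutativity thus pass to the limit. So does the identity
$$U_n^lj-j=\delta_n\sum_{r<l}U_n^rA_nj,$$
which becomes (2-18). This proves (ii).

On shapes, each iterate is an element of the compact group $J_\Delta$. By (i) and freeness of the action, these elements have a unique limit point $g(t)$. The map $g:\mathbb R\to J_\Delta$ is a Borel homomorphism, hence continuous. This proves (iii). ∎

## §3. Discussion

Formula (2-12) confirms the central idea of [1]: the functional space of the partition function is a union of orbit closures of a commutative family of isometric deformations, and the Boltzmann weight is flat on each of them. It also changes that proposal in three respects.

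First, the energy cannot label the orbits, since it is almost surely infinite. Its place is taken by the whole function $\Delta$, whose law has no atoms. Second, the curves of finite genus have total weight zero, so they cannot supply an expansion of $\mathcal Z$. Third, it was suggested in [1] that the CMKdV flow might connect different Jacobi varieties of the NLS equation. By Theorem 3 it stays on the same torus, as the Lax representation also shows for smooth curves.

Three limitations should be noted. We determine $\mathcal Z(d\Delta)$ through the moments (2-13), but do not give a density in terms of the branch points. The flows are canonical limits of Darboux iterations, and we do not prove uniqueness among all solutions of (2-18). Finally, ergodicity on $K_\Delta$ is proved for the full Darboux group. Whether the NLS and CMKdV flows alone fill almost every torus depends on the rational relations among the frequencies $\nu_m(\Delta)$, and we leave this open.

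The elastica in $\mathbb R^n$, mentioned at the end of [1], also remains open here. Lemma 1 extends to it, but our proof of Theorem 1 uses the $2\times2$ form of the monodromy.
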